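\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\hr}{\hat r}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bfseries Sharp curvature decay on Ricci flat manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider complete Ricci flat $n$-manifolds on which $\limsup r^2|\Rm|$ is smaller than a constant $\epsilon(n)$, with no assumption on the volume. We show that they have finite topological type and that their curvature decays at least like the inverse of the volume of balls. If the volume growth is more than quadratic, its order is an integer $m\geq 3$ and $|\Rm|=O(r^{-m})$.
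\end{abstract}

\section*{Introduction}

By a theorem of S. Bando, A. Kasue and H. Nakajima \cite{BKN}, a complete Ricci flat manifold $M^n$ with euclidean volume growth and curvature in $L^{n/2}$ has faster than quadratic curvature decay. V. Minerbe \cite{Min} found a counterpart for slower volume growth. Fix a point $o$, and write $r=d(o,\cdot)$ and $V(R)=\vol B(o,R)$. He assumes
\begin{equation}\label{integral}
\int_M |\Rm|^{\frac n2}\,\frac{r^n}{V(r)}\,dvol<\infty
\end{equation}
together with the inverse doubling condition
\begin{equation}\label{inverse}
\forall\, R_2\geq R_1>0,\quad V(R_2)\geq c\,(R_2/R_1)^\nu\, V(R_1).
\end{equation}
For $\nu>2$, he obtains $|\Rm|=o(r^{-2})$. For $\nu>4\frac{n-2}{n-1}$, he shows that $M$ has finite topological type and that
\begin{equation}\label{old}
|\Rm|=O\left(r^{-\frac{(\nu-2)(n-1)}{n-3}}\right).
\end{equation}

We will see that (\ref{inverse}) can be dropped, that (\ref{integral}) can be weakened and that the curvature is in fact $O(1/V(r))$. Our only hypothesis bears on the asymptotic curvature
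$$A(M)=\limsup_{r\to\infty}\, r^2|\Rm|.$$

\begin{thm}[Curvature decay]\label{main}
For every $n\geq4$, there is $\epsilon(n)>0$ with the following property. Let $M^n$ be a connected complete noncompact Ricci flat manifold with $A(M)<\epsilon(n)$. Then $M$ is diffeomorphic to the interior of a compact manifold with boundary, and
$$|\Rm|=O\left(\frac1{V(r)}\right).$$
More precisely, one of the following holds:
\begin{itemize}
\item[(i)] $V(R)=O(R^2)$;
\item[(ii)] there is an integer $m$, $3\leq m\leq n$, such that $V(R)/R^m$ has a finite positive limit and $|\Rm|=O(r^{-m})$.
\end{itemize}
\end{thm}

\begin{cor}[Integral version]\label{corint}
These conclusions hold on every connected complete noncompact Ricci flat manifold satisfying (\ref{integral}). In particular, such a manifold has cubic curvature decay as soon as $V(R)/R^2$ is unbounded. If $\limsup V(R)/R^\nu>0$ for some real number $\nu>2$, then $|\Rm|=O(r^{-\lceil\nu\rceil})$.
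\end{cor}

The exponent in (\ref{old}) is less than $\nu$ whenever $\nu<n-1$, and for $n\geq5$ the range of (\ref{old}) excludes cubic volume growth. The exponent $m$ in (ii) is attained for every $3\leq m\leq n-1$. When $m=n$, the manifold is ALE \cite{BKN}, and the better rate $r^{-n-2}$ is known \cite{KS}. The threshold is optimal too: with quadratic volume growth, (\ref{integral}) does not give any rate $r^{-2-\delta}$, and $A(M)$ can be positive and arbitrarily small. In case (i), we do not determine the exact order of the volume growth.

Let us compare this with the work done since \cite{Min}. G. Carron \cite{Car} removed the volume hypothesis from the pointwise flatness criterion of \cite{Min}: if $r^2|\Rm|$ is small \emph{everywhere}, $M$ is flat. As for the decay, X. Chen and Y. Li \cite[theorem 1.3]{CL} describe the ends with $|\Rm|\leq K(r)r^{-2}$, $\int^\infty K(s)\,ds/s<\infty$, and controlled holonomy; their polynomial rate is still (\ref{old}). Earlier, A. Petrunin and W. Tuschmann \cite{PT} had obtained finite topological type for manifolds with $A(M)=0$ which are assumed to be asymptotic to a metric cone. In dimension four, more is known. S. Sun and R. Zhang \cite{SZ} classified the hyperk\"ahler ends with curvature in $L^2$. M. Li and R. Zhang \cite{LZ} recently proved that a Ricci flat four-manifold with $A(M)<\infty$ has a unique asymptotic cone and finite topological type, and they announce a description of the asymptotic models. So the new content of theorem \ref{main} lies in dimension $n\geq5$.

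\medskip

The proof uses rescaling instead of Sobolev inequalities. Here is the plan.

The first section studies the limits of rescaled manifolds whose curvature tends to zero away from the base point. We introduce an almost monotone function of the radius. When it is constant, the local covers look like $\R^m\times\R^{n-m}$, unless the limit is one-dimensional. This is a variant of the Key Lemma of \cite{PT}.

The second section contains two vanishing theorems on this model. The first one says that the Bianchi identities forbid every decay rate strictly between $0$ and $m$. It takes the place of the refined Kato inequality used in \cite{Min}.

In the third section, we prove that our function remains almost monotone on intervals of arbitrary length. For $m\geq3$, this comes from a three annulus inequality in the spirit of \cite{CT}. For $m=2$, it comes from the Gauss--Bonnet formula on a quotient surface, a tool which is also used in \cite{LZ}. We then count the bad scales as in \cite{CN}, and find that the geometry eventually settles down to a single type.

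The fourth section treats each of these types, which proves the theorem, and ends with examples.

\medskip

Throughout, $M$ is a connected complete noncompact Ricci flat manifold of dimension $n\geq4$, with a base point $o$. We write $\Delta=\tr\nabla^2$ and
$$\kappa(R)=R^2\max_{\{r=R\}}|\Rm|.$$

\section{Flat limits.}

\subsection{Charts.}

The \emph{chart} centered at a point $x\neq o$ is the restriction $q$ of $\exp_x$ to the ball $B$ of radius $r(x)/10$ in $T_xM\simeq\R^n$. Suppose $r(x)=1$ and $\kappa\leq1$ on $[1/2,2]$. Then $q$ is a local diffeomorphism, and the interior estimates for the equation $\Delta\Rm=\Rm*\Rm$ (see \cite[section 2]{Car}) give, for every $j$,
\begin{equation}\label{chart}
\|q^*g-g_{\R^n}\|_{C^j(B)}\leq C(n,j)\sup_{[1/2,2]}\kappa .
\end{equation}
Norms of functions and tensors will be computed in charts, after rescaling. No injectivity radius is involved.

\begin{defn}
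A sequence $(M_i,o_i)$ is \emph{flattening} if $\kappa_i\leq\epsilon_i$ on $[\epsilon_i,\infty[$, with $\epsilon_i\to0$. Its pointed Gromov--Hausdorff limit $(X,p)$ is called a \emph{flat limit}. We still denote $d(p,\cdot)$ by $r$.
\end{defn}

Such limits are taken along a fixed nonprincipal ultrafilter, which spares us repeated extractions. If $x_i$ tends to a point other than $p$, the charts $q_i$ centered at $x_i$ converge to a map $q:B\to X$, which we call a chart of $X$. The limit metric on $B$ is euclidean. By path lifting, $q$ sends each ball contained in $B$ onto the ball of the same radius. If $q(z)=q'(z')$, the two charts differ near $z$ and $z'$ by a euclidean isometry, which is a limit of transition maps between $q_i$ and $q_i'$. We need the following local result.

\begin{thm}[Fukaya {\cite[sections 3 and 4]{Fuk}}]\label{fukaya}
Each chart $q$ of $X$ carries a nilpotent Lie algebra $\g$ of Killing fields of $\R^n$, whose local flows are limits of local isometries $\gamma_i$ with $q_i\circ\gamma_i=q_i$. Near each point $z$, the fiber of $q$ through $z$ is an embedded piece of the $\g$-orbit of $z$.
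\end{thm}

In particular, if $T_i$ is a tensor field on $M_i$ and $q_i^*T_i$ converges locally uniformly, the limit is $\g$-invariant.

Here $\g$ is abelian. Indeed, its linear parts form a nilpotent subalgebra of $\mathfrak{so}(n)$, so they commute. A bracket is therefore a translation, which lies in the sum of their images. By nilpotency, it also lies in their common kernel. These two spaces are orthogonal.

\subsection{An almost monotone quantity.}

Enumerate, by $k\geq1$, all finite families $(a_{ij})_{1\leq i<j\leq N}$, $N\geq 2$, of rational numbers in $[0,2]$. For a compact metric space $Y$ with diameter at most $2$, set
$$F_k(Y)=\max_{y_1,\dots,y_N\in Y}\ \min_{i<j}\,\big(d(y_i,y_j)-a_{ij}\big),\qquad
\mathcal E(Y)=\sum_{k\geq1}2^{-k}\big(F_k(Y)-F_k([0,1])\big).$$
If some map $Y\to Y'$ decreases no distance by more than $\tau$, then $\mathcal E(Y)\leq\mathcal E(Y')+\tau$. So $\mathcal E$ is continuous for the Gromov--Hausdorff distance.

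\begin{lem}\label{rigid}
If $\phi:Y\to Y'$ is noncontracting and $\mathcal E(Y)=\mathcal E(Y')$, then $\phi$ is a surjective isometry.
\end{lem}

\begin{proof}
We have $F_k(Y)=F_k(Y')$ for every $k$. Hence every finite subset of $Y'$ admits a noncontracting map to $Y$ and, by compactness, there is a noncontracting map $\phi':Y'\to Y$. A noncontracting map of a compact metric space to itself is a surjective isometry. Apply this to $\phi'\phi$ and $\phi\phi'$.
\end{proof}

On $M$, or on a flat limit, let $Y_R$ be the set $\{r\leq R\}$ with the distance $d/R$, and put
$$E(R)=\mathcal E(Y_R).$$
The function $E$ is continuous, takes its values in $[0,4]$ and passes to limits locally uniformly. By lemma \ref{rigid}, $E(R)=0$ means that $Y_R$ is a segment starting at the base point.

For each point $x$, choose a unit speed minimizing geodesic $\gamma_x$ from $o$ to $x$, and set $\phi_s(x)=\gamma_x(s\,r(x))$ for $0<s\leq1$. The next lemma is a radial comparison, of the kind introduced in \cite{Abr}.

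\begin{lem}\label{mono}
Let $0<\delta\leq1/4$ and $R_1\leq R_2$. Assume $\kappa\leq\delta$ on $[\delta R_1,\infty[$ and $\int_{R_1}^{R_2}\kappa(R)\,dR/R\leq\delta$. Then $\phi_{R_1/R_2}:Y_{R_2}\to Y_{R_1}$ decreases no distance by more than $16\sqrt\delta$. In particular,
$$E(R_2)\leq E(R_1)+16\sqrt\delta.$$
\end{lem}

\begin{proof}
Put $R_0=\delta R_1$, $\tau=\sqrt\delta$ and $f=r^2/2$. Apply the second variation formula along $\gamma_x$, with fields vanishing at time $R_0$ and growing linearly. For $r>R_0$, it gives, in the barrier sense,
\begin{equation}\label{hess}
\nabla^2f\leq(1+\omega(r))\,g,\qquad \omega(r)=\frac{R_0}{r-R_0}+\frac1r\int_{R_0}^r\kappa .
\end{equation}
For $s\geq R_1$, the function $\omega$ is bounded on $[\tau s,2s]$ by $\bar\omega(s)=\frac1{\tau s}\big(2R_0+\int_{R_0}^{2s}\kappa\big)$. Fubini's theorem yields $\int_{R_1}^{R_2}\bar\omega\,ds/s\leq7\delta/\tau=7\tau$.

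Take $x_1,x_2$ in $Y_{R_2}$, and set $a_j=r(x_j)/R_2$ and $D(s)=d(\gamma_{x_1}(a_1s),\gamma_{x_2}(a_2s))$. We always have $D(s)/s\leq a_1+a_2$, so we may assume $a_1+a_2>2\tau$. Suppose $0<D(s)/s<a_1+a_2-2\tau$. A minimizing geodesic $c:[0,D]\to M$ between these two points then stays in $\{\tau s\leq r\leq2s\}$. The vector $a_js\,\gamma_{x_j}'(a_js)$ is a supergradient of $f$, so the first variation formula and (\ref{hess}) give, for almost every such $s$,
$$sD'(s)\leq(f\circ c)'(D^-)-(f\circ c)'(0^+)\leq(1+\bar\omega(s))\,D(s).$$
Thus $u(s)=\min(D(s)/s,\ a_1+a_2-2\tau)$ satisfies $su'\leq2\bar\omega$ almost everywhere, and
$$D(R_2)/R_2\leq u(R_2)+2\tau\leq D(R_1)/R_1+16\tau.\qedhere$$
\end{proof}

\subsection{Conical limits.}

On a flat limit, $E$ is therefore nonincreasing. We call the limit \emph{conical} if $E$ is constant.

\begin{prop}\label{cone}
Let $(X,p)$ be a conical flat limit.
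\begin{itemize}
\item[(a)] Suppose $X$ is a line, or a half-line with endpoint $p$. Then, in each chart, $r$ is smooth, $|dr|=1$, $0\leq\nabla^2(r^2/2)\leq1$, and the level sets of $r$ are flat and are locally orbits of $\g$.
\item[(b)] Otherwise, the spheres centered at $p$ are connected and there is an integer $m\geq2$, called the \emph{type}, with the following property. Each chart has orthonormal affine coordinates $(x,y)\in\R^m\times\R^{n-m}$ in which $r=|x|$ and $\g$ contains the translations in $y$. If $m=2$, $\g$ contains nothing else.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: homotheties.} Define $\phi_s$ on $X$ by means of limits of minimizing geodesics. By lemma \ref{mono}, $\phi_s:Y_R\to Y_{sR}$ is noncontracting for every $R$. By lemma \ref{rigid}, $\phi_s$ is a homothety of $X$ onto itself, with ratio $s$.

Fix a chart $q:B\to X$, and view $r$ and $f=r^2/2$ as functions on $B$. By (\ref{hess}), $|z|^2/2-f$ is convex. Given $z_0\in B$, put $x_s=\phi_s^{-1}(q(z_0))$. The function $r(x_s)-d(x_s,q(\cdot))$ is at most $r$, with equality at $z_0$. The minimizing geodesics from $x_s$ to $q(B)$ stay in $\{r\geq r(z_0)-\diam B\}$, away from $p$. Hessian comparison on $M_i$ then shows that the Hessian of this function is at least $-1/d(x_s,q(B))$. Letting $s$ go to $0$, we see that $r$ is a supremum of convex functions.

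Hence $f$ is $C^{1,1}$, with $0\leq\nabla^2f\leq1$. A segment from $q(z)$ to $\phi_s^{-1}(q(z))$ lifts to a segment along which $r$ grows at unit speed. So $|dr|=1$ and, for $s$ close to $1$,
\begin{equation}\label{flow}
\phi_s^{-1}(q(z))=q\big(z+(s^{-1}-1)\nabla f(z)\big).
\end{equation}

The homotheties identify $X\setminus\{p\}$ with $\{r=1\}\times\,]0,\infty[$. If this space is disconnected, $X$ contains a line through $p$, so it splits \cite{CC}; since $p$ disconnects it, $X$ is a line. If $\g$ has an orbit of codimension one in some chart, the sphere $\{r=1\}$ has an isolated point. It is then disconnected or reduced to a point, and we are in case (a).

\emph{Step 2: $r$ is the distance to an orbit.} Consider the Lipschitz map $\pi(z)=z-\nabla f(z)$. Where it exists, $d\pi$ is symmetric and $0\leq d\pi\leq1$. Let $v$ be a unit vector orthogonal to $\g(z)$. For small $t>0$, theorem \ref{fukaya} gives $d(q(z),q(z+tv))=t$, so that (\ref{flow}) implies
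$$t/s\leq\big|tv+(s^{-1}-1)\big(\nabla f(z+tv)-\nabla f(z)\big)\big|.$$
Differentiating at $s=1$, we get $\langle\nabla f(z+tv)-\nabla f(z),v\rangle\geq t$. It follows that $d\pi_z(v)=0$. Besides, $f$ is $\g$-invariant, so $\pi$ commutes with the flows of $\g$. Thus, almost everywhere,
\begin{equation}\label{kernel}
\g(z)^\perp\subset\ker d\pi_z,\qquad d\pi_z(\R^n)\subset\g(\pi(z)).
\end{equation}

Let $G$ be the connected group of isometries of $\R^n$ generated by $\g$. The distance to an orbit of its closure $\overline G$, composed with $\pi$, has zero differential almost everywhere. So $\pi(B)$ lies in one orbit of $\overline G$. This orbit is a submanifold foliated by $G$-orbits, and $\pi$ is tangent to the foliation. Hence, near any point, $\pi$ takes its values in an embedded piece $S$ of a single $G$-orbit.

For $K\in\g$, skew-symmetry gives $\langle K(\pi(z)),\nabla f(z)\rangle=\langle K(z),\nabla f(z)\rangle=0$. So $z\mapsto(\pi(z),\nabla f(z))$ is a Lipschitz map to the normal bundle of $S$, and it is a right inverse of the normal exponential map. Its image is open, by invariance of domain. On this image, the normal exponential map is smooth with Lipschitz inverse, so it is a diffeomorphism. Therefore $r$ is smooth. In case (a), the fibers of $q$ are locally the level sets of $r$. These are then orbits of an abelian algebra, so they are flat. This proves (a).

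\emph{Step 3: the orbit is affine.} We are now in case (b), so $X\setminus\{p\}$ is connected. The codimension $m$ of $S$ equals $\dim\ker d\pi$. It is locally constant, hence the same in all charts. By (\ref{kernel}) and step 1, $m\geq2$.

Put $\xi=\nabla f(z)$ and $A_\xi=\langle\II_S,\xi\rangle$. The map $d\pi_z$ vanishes on the normal space of $S$ and equals $(1-A_\xi)^{-1}$ on its tangent space. Since $0\leq d\pi\leq1$, we have $A_\xi\leq0$. The nonnegative function
$$h(z)=-\tr A_\xi=-\langle\vec H_S(\pi(z)),\xi\rangle$$
is determined by the eigenvalues of $\nabla^2f$, so it descends to a continuous function on $X\setminus\{p\}$. Suppose its restriction to a sphere has a minimum at $q(z)$. Keeping $\pi(z)$ fixed, we can move $\xi$ in an open subset of a round sphere of dimension $m-1\geq1$. A linear form with a nonnegative local minimum on such a sphere is zero. So $\vec H_S$ vanishes at $\pi(z)$, hence on $S$ by homogeneity, and $h=0$ near $z$. The zero set of $h$ is thus nonempty, open and closed: $h=0$ everywhere.

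Consequently $A_\xi=0$ for an open set of normal vectors $\xi$, and $S$ is a piece of an affine subspace. So $f$ is a polynomial on $B$, equal to $|x|^2/2$ in suitable coordinates.

Finally, $\g$ preserves $\{x=0\}$ and acts transitively on it. Being abelian, it acts there by fields of constant length, that is, by translations. Its elements thus have the form $(x,y)\mapsto(\Lambda x,v)$, with commuting skew-symmetric matrices $\Lambda$. At a generic $x$, $\Lambda x=0$ forces $\Lambda=0$. By (\ref{kernel}), $\g(z)$ contains $\{0\}\times\R^{n-m}$, so $\g$ contains the translations in $y$. For $m=2$, any further element would produce orbits of codimension one, which step 1 excludes.
\end{proof}

\subsection{A smooth distance function.}\label{smooth}

Let $\chi$ be a smooth radial function on $\R^n$ with $\int\chi=1$ and $\int|v|^2\chi=0$, rescaled so as to have very small support. Convolution by $\chi$ preserves quadratic polynomials and harmonic functions. Let $\zeta\geq0$ be smooth, supported in $]1/8,2[$ and positive on $[1/5,3/2]$. For $j\in\Z$, we set
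$$f_j(x)=\frac12\int_{T_xM}r^2(\exp_x2^jv)\,\chi(v)\,dv\quad\text{on }\{2^{j-2}<r<2^{j+2}\},$$
and we define $\hr$ by
$$\frac{\hr^2}2=\frac{\sum_j\zeta(4^{-j}f_j)\,f_j}{\sum_j\zeta(4^{-j}f_j)} .$$
Then $|\hr/r-1|\leq1/10$, and $\hr$ is smooth in the region where $\kappa$ is small. Whenever we rescale the metric, we rescale $\hr$ like a distance.

In charts, the kernels defining the $f_j$ converge smoothly to convolution kernels. So, along a flattening sequence with conical limit, $\hr$ converges smoothly in each chart. In case (b), its limit is $|x|$. In case (a), its limit is $\g$-invariant and $C^1$-close to $r$. In both cases, the limit has no critical point. Hence two nearby points of a level set of $\hr$ are joined by a short path inside that level set. It follows that, for large $i$, the set $\{\hr=1\}$ is disconnected if $X$ is a line, and is otherwise connected with bounded intrinsic diameter. This diameter tends to $0$ if $X$ is a half-line.

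\section{Two vanishing theorems.}

In this section, $(M_i,o_i)$ is a flattening sequence with a conical limit of type $m\geq3$. The model space
$$\Omega=(\R^m\setminus\{0\})\times\R^{n-m}$$
is then simply connected.

\begin{lem}[Continuation]\label{cont}
Let $T_i$ be tensor fields on $M_i$ which converge locally uniformly, in every chart, to real analytic tensors. Then the limit in any given chart extends to a real analytic tensor $T$ on $\Omega$, independent of $y$. Each germ of $T$ is the limit of $T_i$ in a chart in which $r=|x|$.
\end{lem}

\begin{proof}
Place the given chart in $\Omega$ by proposition \ref{cone}. If $z$ is one of its points, the chart centered at $q_i(z)$ can be placed around $z$ so that the transition maps converge to the identity. Since $r^2$ is a polynomial in each chart, $r=|x|$ in the new chart as well. Its radius is $r(z)/10$, and the two limits of $T_i$ agree near $z$. In finitely many such steps, we continue the limit along any path in $\Omega$. The monodromy theorem gives $T$. It is independent of $y$, because $\g$ contains the translations in $y$.
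\end{proof}

\begin{prop}[Forbidden rates]\label{weyl}
Put $w_i(s)=\max_{\{r=s\}}|\Rm_i|$ and let $0<\beta<\alpha<m$. It is impossible to have $w_i(1)>0$ and
$$w_i(s)\leq2\max(s^{-\alpha},s^{-\beta})\,w_i(1)$$
on intervals exhausting $]0,\infty[$.
\end{prop}

\begin{proof}
Suppose these hold. By (\ref{chart}), $\Rm_i/w_i(1)$ converges smoothly in every chart. The limit is a harmonic field of algebraic Weyl tensors, satisfying the second Bianchi identity. Start from points where $w_i(1)$ is attained. Lemma \ref{cont} gives such a field $W\neq0$ on $\Omega$, depending only on $x$, with $|W|\leq2\max(|x|^{-\alpha},|x|^{-\beta})$.

Expand the components of $W$ in spherical harmonics. The bound excludes every homogeneity except $2-m$ and $1-m$. So
$$W=\big(P_0+P_1(\partial_x)\big)|x|^{2-m},$$
where $P_0$ is a Weyl tensor of $\R^n$ and $P_1(\xi)$ is a Weyl tensor depending linearly on $\xi\in\R^m$. View them in $\Lambda^2\otimes\Lambda^2$, with exterior products acting on the first factor. The second Bianchi identity says that
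$$\xi\wedge P_0=0,\qquad\xi\wedge P_1(\xi)=|\xi|^2Q$$
for all $\xi\in\R^m$ and some fixed $Q\in\Lambda^3\otimes\Lambda^2$.

We claim that $Q=0$. We have $\xi\wedge Q=0$ for every $\xi\in\R^m$, which proves the claim if $m\geq4$. If $m=3$, it gives $Q=(e_1\wedge e_2\wedge e_3)\otimes\omega$ for some $2$-form $\omega$. With $P=P_1(\xi)$, we have
$$|\xi|^2Q_{abcde}=\xi_aP_{bcde}+\xi_bP_{cade}+\xi_cP_{abde}.$$
The first Bianchi identity gives $Q_{[abcd]e}=0$. This means that $e_1\wedge e_2\wedge e_3\wedge\iota_v\omega=0$ for all $v\in\R^n$, so $\omega\in\Lambda^2\R^3$. Since $P$ is trace free, $\sum_{b,c}Q_{abcbc}=0$, and therefore $\omega=0$.

Now let $P$ be a Weyl tensor with $\xi\wedge P=0$ and $\xi\neq0$. Taking a trace gives $\iota_\xi P=0$, hence $|\xi|^2P=\iota_\xi(\xi\wedge P)=0$. So $P_0$ and $P_1$ vanish, a contradiction.
\end{proof}

The second vanishing theorem will serve to reach the exponent $m$ itself.

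\begin{prop}\label{third}
Let $k\in\{m,m+2\}$. Let $T$ be a real analytic tensor on $\Omega$, independent of $y$, which is locally of the form $\partial^3\varphi$ with $|x|^{-k}\varphi$ harmonic. If $|T|\leq C(|x|^{-1/2}+|x|^{-3/2})$, then $T=0$.
\end{prop}

\begin{proof}
As $\Omega$ is simply connected, a local $\varphi$ extends to $\Omega$ with $\partial^3\varphi=T$. By analyticity, $|x|^{-k}\varphi$ remains harmonic. The Hessian of $\partial_{y_a}\varphi$ is constant and tends to $0$ as $|x|\to\infty$, so $\partial_{y_a}\varphi$ is affine. Thus $\varphi$ is the sum of $\varphi_0(x)=\varphi(x,0)$ and a quadratic polynomial. Moreover $\Delta_y\varphi$ is a constant $c$, and $c|x|^{-k}$ is harmonic, so $c=0$. Hence $|x|^{-k}\varphi_0$ is harmonic on $\R^m\setminus\{0\}$.

The projection on the spherical harmonics of degree $l$ is an average over $O(m)$ against a character. So the projection of $\varphi_0$ obeys the same bound on third derivatives, up to a constant. It is the sum of two homogeneous functions, of integer degrees $k+l$ and $k+2-m-l$. The bound forces the third derivatives of each to vanish, unless its degree is $2$. That happens only for the second one, with $l=k-m\in\{0,2\}$, and it is then a quadratic polynomial.
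\end{proof}

\section{Necks.}

From now on $A(M)<\epsilon$. A radius is called \emph{large} if it exceeds some number, which may depend on $M$ and on all the parameters.

\subsection{Conical radii.}

\begin{defn}
A radius $R$ is \emph{$\eta$-conical} if $\kappa\leq\eta$ on $[\eta R,\infty[$ and the oscillation of $E$ on $[\eta R,R/\eta]$ is at most $\eta$.
\end{defn}

If $R_i$ is $\eta_i$-conical in $M_i$ and $\eta_i\to0$, then $(M_i,R_i^{-2}g_i,o_i)$ is a flattening sequence with conical limit. This turns proposition \ref{cone} into estimates at $\eta$-conical radii, for small $\eta$.

\begin{lem}\label{short}
Let $0<\eta<1$, $0<\tau\leq\eta/10$ and $L\geq\eta^{-2}$. If $\epsilon$ is small enough in terms of $\tau$ and $L$, the following holds for large $R$.
\begin{itemize}
\item[(1)] $E(R')\leq E(R)+\tau$ for $R\leq R'\leq LR$.
\item[(2)] If $R$ is not $\eta$-conical, then $E(R/\eta)\leq E(\eta R)-\eta+2\tau$.
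\item[(3)] $[R,L_\eta R]$ contains an $\eta$-conical radius, where $L_\eta$ depends only on $\eta$.
\end{itemize}
\end{lem}

\begin{proof}
(1) follows from lemma \ref{mono}. In (2), $E$ takes two values which differ by more than $\eta$ on $[\eta R,R/\eta]$. By (1), the larger one comes first, and two more applications of (1) give the claim. (3) follows from (2), since $0\leq E\leq4$.
\end{proof}

Fix $\sigma>0$. We let $\eta_0=\eta_0(n,\sigma)$ be a small constant, which will be decreased finitely many times in this section.

\begin{defn}
A \emph{neck} is an interval of $\eta_0$-conical radii on which $E\geq\sigma$.
\end{defn}

Let $R$ belong to a neck. The condition $E\geq\sigma$ rules out half-lines as limits. By \ref{smooth}, $\hr$ has no critical point on $\{R/8\leq\hr\leq8R\}$, and there are two possibilities. If $\{\hr=R\}$ is disconnected, we say that $R$ has type $1$. Otherwise, there is an integer $m\geq2$ with $|\Delta(\hr^2/2)-m|<1/4$ on this annulus, and we say that $R$ has type $m$. The type is constant along a neck. When such radii become more and more conical, the limit is a line for type $1$, and it has type $m$ for type $m\geq2$.

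We want to show that $E$ hardly increases along a neck, however long it is.

\subsection{Necks of type at least three.}

\begin{lem}\label{neck3}
Let $[R_1,R_2]$ be a neck of type $m\geq3$, with $R_1$ large. On this neck,
$$\kappa(R)\leq\epsilon\,\max(R_1/R,\ R/R_2)^{1/2}.$$
\end{lem}

\begin{proof}
If $\eta_0$ is small, every $R$ in such a neck satisfies
$$\kappa(R)\leq\frac12\sup_{\eta_0\leq s\leq1/\eta_0}\min(s,1/s)^{1/2}\,\kappa(sR).$$
Indeed, a sequence of counterexamples with $\eta_0\to0$ would contradict proposition \ref{weyl}, with $\alpha=5/2$ and $\beta=3/2$. Define $u(R)=\min(R/R_1,R_2/R)^{1/2}$ on the neck and $u=1$ elsewhere. Let $S$ be the supremum of $u\kappa$ on $[\eta_0R_1,R_2/\eta_0]$. The inequality above gives $u\kappa\leq S/2$ on the neck, and $u\kappa\leq\epsilon$ on the rest of this interval. So $S\leq\epsilon$.
\end{proof}

\subsection{Necks of type two.}

Here the curvature need not decay faster than quadratically. We show instead that the cone angle cannot increase.

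\begin{lem}\label{neck2}
\begin{itemize}
\item[(1)] For every $\tau>0$, there is $\eta_1(n,\sigma,\tau)>0$ such that every neck $[R_1,R_2]$ of type $2$ with $\eta_1$-conical endpoints satisfies $E(R_2)\leq E(R_1)+\tau$.
\item[(2)] If $[R_1,\infty[$ is a neck of type $2$, then $V(R)=O(R^2)$.
\end{itemize}
\end{lem}

\begin{proof}
We write $\Psi$ for quantities which tend to $0$ with $\eta_0$, uniformly along the neck, and $\Psi_1$ for quantities which tend to $0$ with $\eta_1$. These bounds and the constants may depend on $n$ and $\sigma$, but not on the length of the neck. For (2), we take $\eta_1=\eta_0$.

\emph{Step 1: a fibration over a surface.} On $N=\{R_1/8<\hr<8R_2\}$, the Hessian of $\hr^2/2$ has two eigenvalues close to $1$, and the others are close to $0$. This defines a field of planes. If it is not orientable, we replace $N$ by the double cover which orients it.

Consider a limit of rescaled annuli of $N$, at more and more conical radii. The transition maps between its charts act on the $x$-plane by rotations. By proposition \ref{cone}, they are discrete modulo the translations in $y$. So the limit is an annulus in a flat cone, of some angle $\Theta$. The flat limit $X$ is this cone in the orientable case, and its quotient by a reflection in the other case. In each of the two cases, the value of $E$ on $X$ is a continuous nondecreasing function of $\Theta$, which tends to $0$ with $\Theta$. The bound $E\geq\sigma$ and the Bishop--Gromov inequality keep $\Theta$ in a compact subset of $]0,\infty[$.

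At each radius $R=2^jR_1$ of the neck, pull back the angular coordinate of a nearby cone by a Gromov--Hausdorff approximation, and mollify it with $\chi$. This gives a map $\theta_j:\{R/4<\hr<4R\}\to\R/2\pi\Z$. In rescaled charts, it is $\Psi$-close in $C^{10}$ to $\frac{2\pi}\Theta\arg x$, up to a constant. On overlaps, $\theta_{j+1}-\theta_j$ is close to a constant. Adding constants successively and using a partition of unity, we obtain one function $\theta$. Then
$$F=(F^1,F^2)=(\hr,\theta)$$
is a proper submersion onto $\mathcal B=\,]R_1/2,2R_2[\,\times S^1$. We call $t$ the first coordinate of $\mathcal B$. At each scale, $F$ is a Gromov--Hausdorff approximation to a cone and, in charts, is $\Psi$-close in $C^{10}$ to the projection on that cone. Near $R_1$ and $R_2$, the errors can be taken to be $\Psi_1$.

Two points of a fiber are close in $N$, so a chart shows that they are joined by a short path in the fiber. Thus the fibers are connected, and their intrinsic diameter $\ell$ is at most $\Psi_1R_1$ over $\{t=R_1\}$. Their second fundamental form is at most $\Psi/t$. Moving them by horizontal lifts of radial paths, we get $|\partial_t\log\ell|\leq\Psi/t$. Hence
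\begin{equation}\label{fiber}
\ell/t\leq\Psi_1\,(R_1/t)^{1/2}.
\end{equation}

\emph{Step 2: a curvature inequality on the base.} For a function $u$ on $N$, let $\bar u=F_*(u\,dvol)/F_*(dvol)$ be its average along the fibers. Define a metric $\bar g$ on $\mathcal B$ by $\bar g^{ab}=\overline{\langle dF^a,dF^b\rangle}$. Write $K$ for its curvature, and $F_*(dvol)=e^\psi dvol_{\bar g}$. Integration by parts shows that the operator $L=\Delta_{\bar g}+\nabla\psi\cdot\nabla$ satisfies $Lv=\overline{\Delta(v\circ F)}$, that is,
$$L=\bar g^{ab}\,\partial_a\partial_b+\overline{\Delta F^a}\,\partial_a .$$

Rescale so that $t\simeq1$. If $Z$ is the horizontal lift of a coordinate field, the corresponding derivative of $F_*(u\,dvol)$ is $F_*(\operatorname{div}(uZ)\,dvol)$. So averaging is bounded in $C^j$ for $j\leq4$. In particular, the coefficients of $L$ are $\Psi$-close in $C^2$ to those of the laplacian of the flat cone. Next, $|u-\bar u\circ F|\leq C\ell\,\|u\|_{C^1}$, and interpolation gives
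$$\|u-\bar u\circ F\|_{C^2}\leq C\ell^{1/2}\|u\|_{C^4}.$$
We apply this to $\langle dF^a,dF^b\rangle$ and $\Delta F^a$. The Bochner inequality $\frac12\Delta|du|^2-\langle du,d\Delta u\rangle\geq\frac1n(\Delta u)^2$, written for $u=v\circ F$, becomes
$$\tfrac12L|dv|^2-\langle dv,dLv\rangle\geq\tfrac1n(Lv)^2-C\ell^{1/2}\|v\|^2_{C^3}.$$
The left-hand side equals $|\nabla^2v|^2+(K\bar g-\nabla^2\psi)(\nabla v,\nabla v)$. At a given point, choose $v$ with prescribed unit gradient and zero Hessian. Scaling back and using (\ref{fiber}), we obtain
\begin{equation}\label{BE}
K\bar g-\nabla^2\psi\geq\tfrac1n\,d\psi\otimes d\psi-\mathsf e\,\bar g,\qquad \mathsf e=\Psi_1\,(R_1/t)^{1/4}\,t^{-2}.
\end{equation}
The comparison with the flat cone also gives
\begin{equation}\label{base}
t^2|K|+t|d\psi|+\big||dt|-1\big|+|\nabla^2(t^2/2)-\bar g|\leq\Psi .
\end{equation}

\emph{Step 3: the angle.} Take the trace of (\ref{BE}), integrate it and use the Gauss--Bonnet formula. Write $k_g$ for the geodesic curvature and $\nu$ for the unit normal pointing towards increasing $t$. Since $\int\mathsf e\leq\Psi_1$, we find
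\begin{equation}\label{GB}
\frac1n\int_{\{R_1\leq t\leq R_2\}}|d\psi|^2+\oint_{\{t=R_2\}}(2k_g+\partial_\nu\psi)\leq\oint_{\{t=R_1\}}(2k_g+\partial_\nu\psi)+\Psi_1 .
\end{equation}
The boundary integrals are $\Psi_1$-close to $2\Theta_2$ and $2\Theta_1$, where $\Theta_j$ is the angle of the approximating cone at $R_j$. So $\Theta_2\leq\Theta_1+\Psi_1$, and $E(R_2)\leq E(R_1)+\Psi_1$. This proves (1).

\emph{Step 4: the volume.} On an infinite neck, the boundary terms in (\ref{GB}) are bounded, so $\int(|d\psi|^2+\mathsf e)<\infty$. Let $C_s$ be the outer parallel curve of $\{t=R_1\}$ at distance $s-R_1$. By (\ref{base}), $|t/s-1|\leq\Psi$ on $C_s$, and the Riccati equation $\partial_sk_g=-k_g^2-K$ keeps $sk_g$ in $[1/2,2]$. The normal exponential map is thus a proper local diffeomorphism, of degree one, and the curves $C_s$ foliate $\{t\geq R_1\}$.

Let a prime denote the derivative along $C_s$. The tangential part of (\ref{BE}) gives $K\geq\psi''+k_g\partial_\nu\psi-\mathsf e$. Hence
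$$\frac d{ds}\oint_{C_s}k_ge^\psi=\oint_{C_s}(k_g\partial_\nu\psi-K)e^\psi\leq\oint_{C_s}(\mathsf e-\psi'')e^\psi=\oint_{C_s}(\mathsf e+\psi'^2)e^\psi .$$
By (\ref{base}), $\psi$ has bounded oscillation on $C_s$. Since $C_s$ is not contractible, its length is at least $cs$, so $\oint_{C_s}k_g$ is bounded below. Therefore
$$\frac d{ds}\log\oint_{C_s}k_ge^\psi\leq C\oint_{C_s}(\mathsf e+|d\psi|^2),$$
and the right-hand side is integrable in $s$. So $e^\psi$ is bounded. As $\bar g$ has quadratic area growth, $V(R)=O(R^2)$.
\end{proof}

\subsection{Conclusion.}

\begin{lem}\label{neck}
Given $\tau>0$, if $\epsilon$ is small enough in terms of $n$, $\sigma$ and $\tau$, every neck $[R_1,R_2]$ with $R_1$ large satisfies $E(R_2)\leq E(R_1)+\tau$.
\end{lem}

\begin{proof}
Choose $\eta_1$ small in terms of $n,\sigma,\tau$, and then $\epsilon$. Lemma \ref{short} deals with necks of bounded ratio. For the others, it allows us to shorten the neck so that both endpoints are $\eta_1$-conical, at a cost of $\tau/2$. For type $1$, both values of $E$ are then close to $\mathcal E([-1,1])$. For type $2$, we use lemma \ref{neck2}. For type $m\geq3$, lemma \ref{neck3} gives $\int_{R_1}^{R_2}\kappa\,dR/R\leq4\epsilon$, and lemma \ref{mono} applies.
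\end{proof}

\begin{prop}[Dichotomy]\label{dicho}
There is $\epsilon(n,\sigma)>0$ such that, if $A(M)<\epsilon(n,\sigma)$, then either $E(R)\leq2\sigma$ for all large $R$, or some interval $[R_1,\infty[$ is a neck.
\end{prop}

\begin{proof}
Put $\tau=\min(\eta_0,\sigma)/10$. Choose $\epsilon$ by lemma \ref{neck} and by lemma \ref{short}, with $\eta=\eta_0$ and $L=\eta_0^{-4}$.

Let $[a,b]$ be an interval of large radii on which $E\geq\sigma$. Take any maximal family of intervals $[\eta_0R_j,R_j/\eta_0]\subset[a,b]$, $1\leq j\leq J$, with disjoint interiors and such that no $R_j$ is $\eta_0$-conical. Across each of them, $E$ drops by at least $\eta_0-2\tau$. There are at most $J+1$ complementary intervals. By maximality, each of these is either of ratio at most $L$, or the union of a neck and two intervals of ratio $\eta_0^{-2}$. So $E$ increases by at most $3\tau$ across it. Altogether,
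\begin{equation}\label{count}
E(b)\leq E(a)+3\tau-J\eta_0/2 .
\end{equation}

If $E\geq\sigma$ at all large radii, (\ref{count}) bounds $J$ independently of $b$. All large radii are then $\eta_0$-conical, and they form a neck. Otherwise, $E(R_0)<\sigma$ at some large $R_0$. If $b>R_0$ and $E(b)>\sigma$, let $a<b$ be the last radius where $E=\sigma$. Then (\ref{count}) gives $E(b)\leq2\sigma$.
\end{proof}

\section{Curvature decay and volume growth.}

\subsection{Thin ends.}

We begin with the first case of the dichotomy. The cross sections carry no metric of positive scalar curvature, and this limits their area. The argument combines the use of the conformal laplacian in \cite{SY} with the concavity argument for isoperimetric profiles \cite{BP}.

\begin{prop}\label{thin}
There is $\sigma(n)>0$ such that, if $A(M)<\sigma$ and $E(R)\leq2\sigma$ for all large $R$, then $\hr$ has no critical point outside a compact set and $V(R)=O(R^2)$.
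\end{prop}

\begin{proof}
As $\sigma\to0$, the rescalings of such manifolds at large radii converge to a half-line. We write $\Psi$ for quantities which tend to $0$ with $\sigma$. By proposition \ref{cone} and paragraph \ref{smooth}, $\hr$ has no critical point far out. Its gradient lines identify the end with $\Sigma\times[R_0,\infty[$, where $\Sigma$ is connected. The level set $\{\hr=R\}$ has diameter at most $\Psi R$ and curvature bounded by $\Psi R^{-2}$. By Gromov's theorem \cite{Gro}, $\Sigma$ is finitely covered by a nilmanifold. So it has no metric of positive scalar curvature \cite{GL}.

\emph{Step 1: a foliation with constant mean curvature.} Fix $y_0\in\Sigma$, and rescale so that a given large radius becomes $1$. For $u\in C^{2,1/2}(\Sigma)$ close to $1$, let $\mathcal H(u)$ be the mean curvature of the graph $\{\hr=u\}$. In charts, $\mathcal H$ is a quasilinear elliptic operator with uniformly controlled coefficients. In the limit, the level sets of $\hr$ are homogeneous. So, if $\mathcal L$ is the linearization of $\mathcal H$ at $1$, both $\mathcal H(1)$ and $\mathcal L1$ are $\Psi$-close to constants in $C^{1/2}$.

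For $w\in C^{2,1/2}(\Sigma)$ and $c\in\R$, evaluation at the extrema of $w$ gives $|c|\leq\|\mathcal Lw-c\|_{C^0}+C\|w\|_{C^0}$. The diameter bound gives $\|w\|_{C^0}\leq|w(y_0)|+\Psi\|w\|_{C^1}$. With the Schauder estimate in charts, we obtain
$$\|w\|_{C^{2,1/2}}+|c|\leq C\big(\|\mathcal Lw-c\|_{C^{1/2}}+|w(y_0)|\big).$$
The operator $(w,c)\mapsto(\mathcal Lw-c,w(y_0))$ has index zero, so it is uniformly invertible.

By the implicit function theorem, for each large $t$ there is a unique function $u_t$, close to $t$ at scale $t$, such that $\mathcal H(u_t)$ is constant and $u_t(y_0)=t$. It is $\Psi$-close to $t$ at this scale, and it depends smoothly on $t$. The same estimate, applied to $\partial_tu_t-1$, shows that $|\partial_tu_t-1|\leq\Psi$. So the graphs $\Sigma_t$ foliate a neighbourhood of infinity, with normal speed $\phi$ satisfying $C^{-1}\leq\phi\leq C$.

\emph{Step 2: the area.} Let $H(t)$ be the mean curvature of $\Sigma_t$, $a(t)$ its area and $v(t)$ the volume it encloses. Then
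$$\dot v=\int_{\Sigma_t}\phi,\qquad\dot a=H\dot v,\qquad\dot H=-\Delta_{\Sigma_t}\phi-|\II|^2\phi .$$
Consider $\mathcal J(w)=\int_{\Sigma_t}(|dw|^2-|\II|^2w^2)$. We have $|\II|\leq C/t$ and $\diam\Sigma_t\leq\Psi t$, so the first nonzero eigenvalue of $\Sigma_t$ is much larger than $|\II|^2$. Hence $\mathcal J$ is nonnegative on functions with zero mean. Since $\dot H$ is constant on $\Sigma_t$, $\phi$ is $\mathcal J$-orthogonal to these functions. So $\phi$ minimizes $\mathcal J$ among the functions with integral $\dot v$.

Let $w>0$ be the first eigenfunction of the conformal laplacian of $\Sigma_t$, with integral $\dot v$. Its eigenvalue is nonpositive:
$$\int\Big(|dw|^2+\frac{n-3}{4(n-2)}\Scal_{\Sigma_t}w^2\Big)\leq0 .$$
A fortiori, $\int(|dw|^2+\Scal_{\Sigma_t}w^2)\leq0$. The Gauss equation reads $\Scal_{\Sigma_t}=H^2-|\II|^2$, so
$$\dot H\dot v=\mathcal J(\phi)\leq\mathcal J(w)\leq-H^2\int w^2\leq-H^2\dot v^2/a .$$
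This says that $Ha$ is nonincreasing. Then $\frac d{dt}a^2=2Ha\,\dot v\leq C\dot v$, so $a\leq C\sqrt v$. Finally $\dot v\leq Ca\leq C\sqrt v$, and $v(t)=O(t^2)$.
\end{proof}

\subsection{Ends of type at least three.}

In this paragraph, $[R_1,\infty[$ is a neck of type $m\geq3$. Letting $R_2$ go to infinity in lemma \ref{neck3}, we find
\begin{equation}\label{first}
\kappa(R)=O(R^{-1/2}).
\end{equation}
By lemma \ref{mono}, $E$ has a limit at infinity. So, for every sequence $R_i\to\infty$, the rescalings $(M,R_i^{-2}g,o)$ have a conical limit of type $m$. By (\ref{chart}), the metric in a rescaled chart at radius $R$ is euclidean up to $O(R^{-1/2})$, with all its derivatives.

We improve (\ref{first}) in three stages. Each of them uses the classical selection of P\'olya peaks.

\begin{lem}\label{polya}
Let $h\geq0$ be locally bounded on $[R_0,\infty[$ and let $\beta<\alpha$. Suppose $h$ is $O(R^{-\beta})$ but not $O(R^{-\alpha})$. Then there are radii $R_i\to\infty$ such that $R_i^\alpha h(R_i)\to\infty$ and
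$$h(sR_i)\leq2\max(s^{-\alpha},s^{-\beta})\,h(R_i)\quad\text{for }s\geq R_0/R_i .$$
\end{lem}

\begin{proof}
The supremum of $h(R)/(R^{-\alpha}+R^{-\beta}/i)$ is finite and tends to infinity with $i$. Choose $R_i$ where this quotient is at least half of its supremum.
\end{proof}

For $h(R)=\max_{\{r=R\}}|\Rm|$ and $\beta=2$, this lemma and proposition \ref{weyl} give at once
\begin{equation}\label{second}
\forall\,\alpha<m,\quad|\Rm|=O(r^{-\alpha}).
\end{equation}
To go further, we need a radial function which converges to its model at a definite rate. As in \cite{Col}, we use a power of a Green function.

\begin{lem}[Radial function]\label{green}
Outside a compact set, there is a smooth function $b$ with $b/r\to1$ and the following property. In each rescaled chart at radius $R$, there are orthonormal affine coordinates in which $b/R=|x|+O(R^{-1/4})$, locally in every $C^j$ norm. Moreover, $V(R)/R^m$ has a finite positive limit.
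\end{lem}

\begin{proof}
At infinity, $|d\hr|\to1$ and $\Delta\hr^2\to2m$, so $\hr^{-1/2}$ is superharmonic. By exhaustion, there is a positive harmonic function $G$ on the end which tends to $0$. The maximum principle gives $G\leq(\hr/R)^{-1/2}\max_{\{\hr=R\}}G$ on $\{\hr\geq R\}$. By the Harnack inequality and lemma \ref{cont}, any normalized blow-down of $G$ is a positive harmonic function on $\R^m\setminus\{0\}$ which tends to $0$ at infinity. By B\^ocher's theorem, it is a multiple of $|x|^{2-m}$.

Set $f=\frac12G^{2/(2-m)}$, so that
\begin{equation}\label{eqf}
2f\Delta f=m|df|^2 .
\end{equation}
Up to constant factors, the blow-downs of $f$ are $|x|^2/2$. Put
$$T=\frac{\nabla^3f}{\Delta f},\qquad h(R)=R\max_{\{r=R\}}|T| .$$
Then $h\to0$. We claim that $h=O(R^{-1/4})$.

Let $\mathcal P$ be the manifold of polynomials $c\,d(\cdot,S)^2$ on $\R^n$, where $c>0$ and $S$ is an affine subspace of codimension $m$. The map $\mathcal N(P)=2P\Delta P-m|dP|^2$, defined on the polynomials of degree at most $2$, vanishes on $\mathcal P$. Its differential at $|x|^2/2$ is
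$$\varphi\mapsto|x|^2\Delta\varphi+2m\,(\varphi-x\cdot\partial_x\varphi).$$
Splitting $\varphi$ according to its degree in $x$, we see that the kernel is spanned by $|x|^2$, the $x_j$ and the $x_jy_a$. This is the tangent space of $\mathcal P$. Therefore $d(P,\mathcal P)\leq C|\mathcal N(P)|$ for $P$ close to $|x|^2/2$.

Take a rescaled chart at a large radius $R$, and multiply $f$ by a constant so that it is close to $|x|^2/2$. Put $\delta=R^{-1/2}+\sup_{[R/2,2R]}h$. Then $\partial^3f=O(\delta)$. By (\ref{eqf}), the second order Taylor polynomial $P'$ of $f$ satisfies $\mathcal N(P')=O(\delta)$. So there is $P\in\mathcal P$ with $f-P=O(\delta)$. The euclidean laplacian of $f^{1-m/2}-P^{1-m/2}$ is $O(R^{-1/2})$ in every $C^j$, so interior estimates give
\begin{equation}\label{approx}
f-P=O(\delta)\quad\text{locally in every }C^j .
\end{equation}

Suppose the claim fails, and apply lemma \ref{polya} with $\alpha=1/4$ and $\beta=0$. Rescale at $R_i$. In every chart, we have $\delta=O(h(R_i))$ and $R_i^{-1/2}=o(h(R_i))$. So $(f-P)/h(R_i)$ converges smoothly to a function $\varphi$ such that $|x|^{-m}\varphi$ is harmonic, and $T/h(R_i)$ converges to $\partial^3\varphi/m$. This limit is nonzero in the chart centered where $h(R_i)$ is attained, and its norm is everywhere at most $2\max(|x|^{-5/4},|x|^{-1})$. This contradicts lemma \ref{cont} and proposition \ref{third}. The claim follows.

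In particular, $|d\log\Delta f|=O(r^{-5/4})$. The sets $\{\hr=R\}$ are connected with intrinsic diameter $O(R)$, so $\Delta f$ tends to a positive constant at the rate $r^{-1/4}$. Multiply $G$ by a constant so that this limit is $m$, and put $b=\sqrt{2f}$. By (\ref{eqf}), $|db|=1+O(r^{-1/4})$. Integrating along minimizing geodesics and along gradient lines of $b$, we get $b/r\to1$. The expansion of $b$ in charts follows from (\ref{approx}) and $\Delta f=m+O(r^{-1/4})$.

Finally, the flux of $G=b^{2-m}$ is constant, so $\int_{\{b=t\}}|db|=c\,t^{m-1}$ with $c>0$. The coarea formula gives $V(R)/R^m\to c/m$.
\end{proof}

\begin{prop}[The exact rate]\label{exact}
We have $|\Rm|=O(r^{-m})$.
\end{prop}

\begin{proof}
This time, put
$$T=\nabla^3(b^{m+2}\Rm),\qquad h(R)=R\max_{\{r=R\}}|T| .$$
In a rescaled chart at radius $R$, let $W$ denote the components of the curvature tensor of $R^{-2}g$, multiplied by $R^{m-2}$. By (\ref{chart}) and (\ref{second}), $W=O(R^{1/16})$ in every $C^j$. With lemma \ref{green}, this gives $h=O(R^{1/16})$. It also shows that, up to errors $O(R^{1/16-1/4})$ in every $C^j$, $W$ is harmonic for the euclidean metric and $\partial^3(|x|^{m+2}W)$ gives the components of the rescaling of $T$ with norm $R|T|$.

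Suppose $h$ is not $O(R^{-1/8})$. Apply lemma \ref{polya} with $\alpha=1/8$ and $\beta=-1/16$, rescale at $R_i$, and put $h_i=h(R_i)$. The errors above are $o(h_i)$. So, in any chart, the second order Taylor polynomial $P_i$ of $|x|^{m+2}W$ satisfies
$$|x|^{m+2}W-P_i=O(h_i)\quad\text{locally in }C^3,\qquad\Delta(|x|^{-m-2}P_i)=O(h_i).$$
The map $P\mapsto\Delta(|x|^{-m-2}P)$ is linear on a space of finite dimension. After changing $P_i$ by $O(h_i)$, we may therefore assume that $|x|^{-m-2}P_i$ is harmonic.

By interior estimates, $(|x|^{m+2}W-P_i)/h_i$ now converges smoothly to some $\varphi$ such that $|x|^{-m-2}\varphi$ is harmonic. The rescalings of $T/h_i$ converge to $\partial^3\varphi$. As before, this limit is nonzero in one chart, and its norm is at most $2\max(|x|^{-9/8},|x|^{-15/16})$. Lemma \ref{cont} and proposition \ref{third}, applied to each component, give a contradiction.

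So $|T|=O(r^{-9/8})$, which is integrable in $r$. Three integrations along the minimizing geodesics from $o$ yield $|b^{m+2}\Rm|=O(r^2)$.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of theorem \ref{main}]
Take $\sigma=\sigma(n)$ from proposition \ref{thin}, and then $\epsilon(n)\leq\sigma$ from proposition \ref{dicho}. In both cases of the dichotomy, the proper function $\hr$ has no critical point outside a compact set. This gives the topological statement.

If $E\leq2\sigma$ at large radii, (i) holds by proposition \ref{thin}. Otherwise, there is an infinite neck. If its type is $1$, $M$ has at least two ends, so it is the product of $\R$ and a compact manifold by the splitting theorem, and (i) holds. If its type is $2$, (i) holds by lemma \ref{neck2}. If its type is $m\geq3$, (ii) holds by lemma \ref{green} and proposition \ref{exact}. In case (i), the bound $|\Rm|=O(1/V(r))$ follows from $|\Rm|=O(r^{-2})$.
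\end{proof}

\begin{proof}[Proof of corollary \ref{corint}]
We use Anderson's $\epsilon$-regularity theorem (\cite{And}; see \cite[section 3.2]{Car} for this form). On a Ricci flat manifold, if
$$I=\frac{s^n}{\vol B(x,s)}\int_{B(x,s)}|\Rm|^{\frac n2}\,dvol$$
is smaller than a dimensional constant, then $s^2|\Rm|(x)\leq C(n)\,I^{2/n}$. Take $s=r(x)/2$. On $B(x,s)$, we have $r\geq s$ and, by the Bishop--Gromov inequality, $V(r)\leq\vol B(x,5s)\leq5^n\vol B(x,s)$. So $I$ is at most $5^n$ times the part of the integral (\ref{integral}) over $\{r\geq s\}$. Hence $A(M)=0$, and theorem \ref{main} applies.
\end{proof}

\subsection{Examples.}

\begin{ex}
For $3\leq m\leq n-1$, take the product of a flat torus of dimension $n-m-1$ and the Schwarzschild metric on $\R^2\times S^{m-1}$ (see the last example of \cite{Min}). The volume grows like $R^m$ and the curvature decays exactly like $r^{-m}$. So the exponent in (ii) cannot be improved. For $m\leq n-2$, this rate is not given by (\ref{old}).
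\end{ex}

\begin{ex}
H.-J. Hein \cite{Hei} built hyperk\"ahler metrics on the complement of a fiber of type $I_b^*$ in a rational elliptic surface. They satisfy $V(R)\asymp R^2$ and $|\Rm|\asymp r^{-2}(\log r)^{-1}$. Their products with flat tori satisfy (\ref{integral}) in every dimension $n\geq4$, since $\int^\infty dr/(r\log^{n/2}r)<\infty$. So the condition that $V(R)/R^2$ be unbounded cannot be omitted from corollary \ref{corint}, even to get a rate $r^{-2-\delta}$.
\end{ex}

\begin{ex}
The riemannian periodic Schwarzschild metrics \cite{Mye,KN,KRWY} are complete and Ricci flat, with quadratic volume growth. They are asymptotic to nonflat Kasner metrics, whose exponents tend to $(1,0,0)$ when the mass becomes small compared with the period. Thus $A(M)$ can be positive and arbitrarily small in case (i), and the bound $O(1/V(r))$ is attained there too.
\end{ex}

\begin{ex}
Stenzel's metrics on $T^*S^k$, $k\geq3$, are Ricci flat and asymptotic to nonflat cones \cite{Ste}. They have euclidean volume growth and $0<A(M)<\infty$. So the smallness of $A(M)$ cannot be replaced by its finiteness in theorem \ref{main}.
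\end{ex}

\end{document}
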